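\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\numberwithin{equation}{section}

\title[The Kadison--Singer problem for matroids]{Hyperbolic polynomials and\\ the Kadison--Singer problem for matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Attach to each element of a matroid a small vector in the cone of a hyperbolic polynomial, for instance a positive semidefinite matrix. We prove that every point of the base polytope can be rounded to a basis with a two-sided spectral error that depends neither on the dimension nor on the degree. This extends the Kadison--Singer theorem of Anari and Oveis Gharan from strongly Rayleigh measures to all matroids. We also determine the role of the rank in the hyperbolic Kadison--Singer problem: for vectors of norm at most $\eps$ and rank at most $r$, the worst discrepancy has exact order $\min\{1,\sqrt{\eps(1+\log r)}\}$. The proofs rest on convexity properties of the zeros along a hyperbolic pencil and use no interlacing families.
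\end{abstract}

\maketitle

\section*{Introduction and Main Results}

A real form $h$ of degree $d$ on $\bR^n$ is {\em hyperbolic} with respect to $e\in\bR^n$ if $h(e)>0$ and $t\mapsto h(te-v)$ has only real zeros for every $v\in\bR^n$. Let $Z(v)$ be the $d$-tuple of these zeros. We write $\tr v$ for their sum, $\|v\|_p$ for the $\ell^p$-norm of $Z(v)$, and $\|v\|=\|v\|_\infty$. The {\em rank} of $v$ is the number of non-zero entries of $Z(v)$. Let $\La_+$ and $\La_{++}$ be the sets of vectors for which all entries of $Z(v)$ are non-negative and positive, respectively, and write $u\le v$ if $v-u\in\La_+$. In the basic example $h$ is the determinant on Hermitian matrices, $e=I$, and $Z(v)$ is the spectrum of $v$. The following facts, due to G\aa rding \cite{G}, are used throughout.

\begin{theorem}\label{garding}
The set $\La_+$ is a closed convex cone with interior $\La_{++}$. The form $h$ is hyperbolic with respect to every $z\in\La_{++}$, and replacing $e$ by $z$ does not change these cones.
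\end{theorem}

The function $\tr$ is linear, and $\|v\|\le t$ if and only if $-te\le v\le te$. Hence $\|\cdot\|$ is a seminorm, and it is increasing on $\La_+$.

Let $M$ be a matroid on a finite set $E$. Its {\em base polytope} $\Pi(M)\subset\bR^E$ is the convex hull of the indicator vectors of its bases. This paper is about the following rounding problem. Given $x\in\Pi(M)$ and small vectors $v_a\in\La_+$, $a\in E$, is there a basis $B$ for which $\sum_{a\in B}v_a$ is close to $\sum_a x_av_a$, with an error independent of $n$, $d$ and $M$?

For partition matroids and matrices of rank one this contains Weaver's form \cite{W} of the Kadison--Singer problem, which was solved by Marcus, Spielman and Srivastava \cite{MSS}. Cohen \cite{C} allowed matrices of any rank and small trace, and Br\"and\'en \cite{B2,B3} passed from the determinant to all hyperbolic polynomials. Anari and Oveis Gharan \cite{AO} obtained a dimension-free upper bound for matrices of rank one when $x$ is the vector of marginals of a homogeneous strongly Rayleigh measure; a hyperbolic version is given in \cite{ZZ}. These proofs use interlacing families and need a stable generating polynomial for the bases. Already for the Fano plane there is no such polynomial \cite{B1}. For general matroids the best result known to us is that of Harvey and Olver \cite{HO}, which concerns $d\times d$ matrices and loses a factor of order $\log d/\log\log d$.

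Our main theorem answers the question affirmatively for every matroid and every hyperbolic polynomial.

\begin{theorem}\label{matroid}
Let $M$ be a matroid on $E$ and let $p\ge1$ be an integer. Suppose that $v_a\in\La_+$ and $p\|v_a\|_p\le\kappa$ for all $a\in E$. Let $x\in\Pi(M)$ and put $\mu=\|\sum_ax_av_a\|$. Then $M$ has a basis $B$ such that
$$\Big\|\sum_{a\in B}v_a-\sum_{a\in E}x_av_a\Big\|\le\big(\sqrt{\mu}+50\sqrt{\kappa}\,\big)^2-\mu .$$
\end{theorem}

\begin{remark}\label{choice}
For $p=1$ the hypothesis is $\tr v_a\le\kappa$. Larger exponents give more when the ranks are large. Suppose that $\|v_a\|\le\eps$ and $\tr v_a\le r\eps$ for some $r\ge1$; the second bound follows from the first if $v_a$ has rank at most $r$. Then $\|v_a\|_p\le r^{1/p}\eps$, and the choice $p=\lfloor1+\log r\rfloor$ allows us to take
$$\kappa=3\eps(1+\log r).$$
\end{remark}

In particular, a matroid with many disjoint bases has a spectrally thin one, and the partitions of \cite{MSS,B3} exist with $\kappa$ in place of the bound on the traces:

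\begin{corollary}\label{thin}
Let $v_a$ and $\kappa$ be as in Theorem \ref{matroid}, and assume that $\sum_av_a\le e$.
\begin{enumerate}
\item If $M$ has $k$ disjoint bases, then some basis $B$ satisfies
$$\Big\|\sum_{a\in B}v_a\Big\|\le\big(k^{-1/2}+50\sqrt\kappa\,\big)^2.$$
\item For each $k\ge1$ there is a partition $E=E_1\cup\dots\cup E_k$ such that
$$\Big\|\sum_{a\in E_i}v_a-\frac1k\sum_{a\in E}v_a\Big\|\le100\sqrt{\kappa/k}+2500\,\kappa,\qquad1\le i\le k.$$
\end{enumerate}
\end{corollary}

We derive Theorem \ref{matroid} from a result about polytopes with short edges.

\begin{definition}
A polytope in $\bR^E$ is of {\em type} $s$, where $s\ge1$, if its vertices lie in $\{0,1\}^E$ and any two adjacent vertices differ in at most $s$ coordinates.
\end{definition}

The cube is of type $1$, and base polytopes of matroids are of type $2$.

\begin{theorem}\label{polytope}
Let $\Pi\subset\bR^E$ be a polytope of type $s$, let $x\in\Pi$, let $v_a\in\La_+$ for $a\in E$, and let $p\ge1$ be an integer. Then $\Pi$ has a vertex $\xi$ such that
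$$\Big\|\sum_{a\in E}(\xi_a-x_a)v_a\Big\|\le10\sqrt{2sp}\;\Big\|\sum_{a:\,0<x_a<1}\|v_a\|_p\,v_a\Big\|^{1/2}.$$
\end{theorem}

For the cube and vectors of rank one, bounds of this shape are due to Kyng, Luh and Song \cite{KLS} for matrices and to Zhang and Zhang \cite{ZZ} for hyperbolic polynomials.

Our last result shows that the logarithm in Remark \ref{choice} is the true price of the rank. For $0<\eps\le1$ and an integer $r\ge1$, let $\calD(\eps,r)$ be the supremum of
$$\min_{\sigma\in\{\pm1\}^E}\Big\|\sum_{a\in E}\sigma_av_a\Big\|$$
over all hyperbolic polynomials and all finite families $v_a\in\La_+$ of norm at most $\eps$ and rank at most $r$ with $\sum_av_a\le e$. The trace condition of \cite{C,B3} leads to the estimate $\calD(\eps,r)=O(\sqrt{\eps r})$.

\begin{theorem}\label{rank}
For all $0<\eps\le1$ and all integers $r\ge1$,
$$\frac14\le\frac{\calD(\eps,r)}{\min\{1,\sqrt{\eps(1+\log r)}\}}\le50 .$$
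\end{theorem}

One step of our argument resembles an idea of Borcea and Shapiro \cite{BS}. They cancel the drift which $1-\la\frac{d}{dx}$ gives to the zeros of a hyperbolic polynomial by means of a translation. What remains is an outward motion in the spectral order, under which the largest zero is a convex function of $\la$. A similar balance between spreading and translation holds for the zeros of $h(tz-v)$ as the point $z$ moves, and we measure these zeros by a Schur-convex function, their $\ell^p$-norm. This norm is convex in $z$, and its second derivative in a direction of the cone is offset by a translation in the same direction (Proposition \ref{zeros}). The translation grows only linearly with $p$, which accounts for the logarithm.

Several ideas are borrowed. The comparison of the number of active constraints with the number of free variables goes back to Beck and Fiala \cite{BF}, and for matroids to \cite{KLSi}. Rounding one binary digit at a time comes from \cite{LSV}. We also give each unrounded variable a reserve which is concave in that variable, release the reserve when it can pay for the rounding, and exclude fractional optima by a second variation. We know this device from recent preprints of Kathuria \cite{K} and of Ezeunala and Jiang \cite{EJ} on signings of matrices. These two works are quoted from memory, and no proof below depends on them. As we recall it, \cite{K} contains a bound of order $\sqrt\eps\log(2r)$ for matrices. For diagonal matrices a logarithmic bound follows from the local lemma \cite{H}. We therefore claim no priority for logarithmic rank dependence in unconstrained signings of matrices. What is new, to our knowledge, is the passage to arbitrary matroids, even for matrices of rank one, and the sharp rank dependence for hyperbolic polynomials.

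Complete proofs are given in \S1. In \S2 we discuss the limits of the theorems and state some open problems.

\section{Proofs of the main results}

Besides Theorem \ref{garding}, the only fact about hyperbolic polynomials that we need is the theorem of Helton and Vinnikov \cite{HV}, in the form given by Lewis, Parrilo and Ramana \cite{LPR}.

\begin{theorem}\label{lax}
If a ternary form $q$ of degree $d$ is hyperbolic with respect to $(1,0,0)$ and $q(1,0,0)=1$, then $q(t,\alpha,\beta)=\det(tI+\alpha A+\beta B)$ for some real symmetric $d\times d$ matrices $A$ and $B$.
\end{theorem}

For $z\in\La_{++}$ let $\|v\|_{p,z}$ be the $\ell^p$-norm of the tuple of zeros of $t\mapsto h(tz-v)$. Call $v$ {\em null} if $Z(v)=0$. This means that $\pm v\in\La_+$, so the notion does not change when $e$ is replaced by $z$. We denote by $D_w$ the derivative with respect to $z$ in the direction $w$.

\begin{proposition}\label{zeros}
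Let $v\in\La_+$ be non-null and let $p\ge1$ be an integer. The function $\Phi(z)=\|v\|_{p,z}$ is positive and smooth on $\La_{++}$. Put also $\Phi_0=-\log h$. For all $z\in\La_{++}$ and $w\in\bR^n$,
\begin{equation}\label{convex}
D_w^2\Phi\ge\frac{2(D_w\Phi)^2}{\Phi},\qquad D_w^2\Phi_0\ge0 .
\end{equation}
If moreover $w\in\La_+$, then
\begin{equation}\label{shift}
D_w^2\Phi\le-2p\,\|w\|_{\infty,z}\,D_w\Phi,\qquad D_w^2\Phi_0\le-2p\,\|w\|_{\infty,z}\,D_w\Phi_0 .
\end{equation}
\end{proposition}

\begin{proof}
The zeros of $h(tz-v)$ are non-negative and not all zero. Thus $\Phi^p$ is their $p$-th power sum, which is a positive rational function without poles on $\La_{++}$.

Fix $z$ and $w$. By Theorem \ref{lax},
$$h(tz+\alpha v+\beta w)=h(z)\det(tI+\alpha A+\beta B),$$
and we may take $A$ diagonal, with entries $a_i\ge0$. For small $\la$ the zeros of $h(t(z+\la w)-v)$ are the eigenvalues of $A(I+\la B)^{-1}$. Hence the function $S(\la)=\Phi(z+\la w)^p$ equals $\tr\big((A(I+\la B)^{-1})^p\big)$, and at $\la=0$
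$$S'=-p\tr(A^pB),\qquad S''=2p\tr(A^pB^2)+p\sum_{k=1}^{p-1}\tr(A^kBA^{p-k}B).$$
Put $m_1=\tr(A^pB)/\tr A^p$ and $m_2=\tr(A^pB^2)/\tr A^p$. For $0\le k\le p-1$ we have $\tr(A^kBA^{p-k}B)=\sum_{i,j}a_i^ka_j^{p-k}B_{ij}^2$, and therefore
$$m_1^2\le\frac{\tr(A^kBA^{p-k}B)}{\tr A^p}\le m_2 .$$
For the lower bound keep the terms with $i=j$ and use the Cauchy--Schwarz inequality. For the upper bound use $p\,a_i^ka_j^{p-k}\le ka_i^p+(p-k)a_j^p$ and the symmetry of $B$. It follows that $(p+1)m_1^2\le S''/(pS)\le(p+1)m_2$. Since
$$\frac{D_w\Phi}{\Phi}=-m_1,\qquad\frac{D_w^2\Phi}{\Phi}=\frac{S''}{pS}-(p-1)m_1^2,$$
we obtain $2m_1^2\le D_w^2\Phi/\Phi\le2p\,m_2$. Furthermore $D_w\Phi_0=-\tr B$ and $D_w^2\Phi_0=\tr B^2$. This proves \eqref{convex}.

If $w\in\La_+$, then $B$ is positive semidefinite with largest eigenvalue $\|w\|_{\infty,z}$. Hence $m_2\le\|w\|_{\infty,z}\,m_1$ and $\tr B^2\le\|w\|_{\infty,z}\tr B$, which gives \eqref{shift}.
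\end{proof}

The central step is a one-sided version of Theorem \ref{polytope}.

\begin{proposition}\label{onesided}
Let $\Pi\subset\bR^E$ be a polytope of type $s$, let $x^0\in\Pi$, let $v_a\in\La_+$ for $a\in E$, and let $p\ge1$ be an integer. Then $\Pi$ has a vertex $\xi$ such that
\begin{equation}\label{goal}
\sum_{a\in E}(\xi_a-x^0_a)v_a\le e+25sp\sum_{a:\,0<x^0_a<1}\|v_a\|_p\,v_a .
\end{equation}
\end{proposition}

\begin{proof}
Replace $\Pi$ by its smallest face containing $x^0$, which is again of type $s$. The coordinates with $x_a^0\in\{0,1\}$ are now constant on $\Pi$. Null vectors have no effect on \eqref{goal}. So it suffices to prove \eqref{goal} with both sums restricted to
$$E'=\{a\in E:\ 0<x_a^0<1,\ v_a\text{ is not null}\}.$$

{\em Step 1: an extremal problem.} Put $c=19sp$ and $\psi(t)=c(1+t-t^2)$. On $[0,1]$ we have
\begin{equation}\label{psi}
c\le\psi\le\tfrac54c<25sp,\qquad|\psi'|\le c,\qquad\psi''=-2c .
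\end{equation}
For $a\in E'$ let $\Phi_a(z)=\|v_a\|_{p,z}$ and
$$f_a(x,z)=\min\big\{x_a+\psi(x_a)\Phi_a(z),\ \lceil x_a\rceil\big\}.$$
The functions $f_a$ are non-negative and lower semicontinuous on $\Pi\times\La_{++}$. Set $y_a^0=x_a^0+25sp\|v_a\|_p$, and for $y\in\bR^{E'}$ define
$$z(y)=e+\sum_{a\in E'}(y_a^0-y_a)v_a,\qquad g_a(x,y)=y_a-f_a(x,z(y)).$$
Let $\Omega$ be the set of pairs $(x,y)$ such that $x\in\Pi$, $z(y)\in\La_{++}$ and $g_a(x,y)>0$ for all $a\in E'$. By \eqref{psi}, $(x^0,y^0)\in\Omega$. We claim that
$$\calF(x,y)=h(z(y))\prod_{a\in E'}g_a(x,y)$$
attains its supremum on $\Omega$.

On $\Omega$ we have $y_a>0$ and $\tr z(y)>0$. As $\tr v_a>0$, the set $\Omega$ is bounded. Since $g_a\le y_a$, all factors of $\calF$ are bounded above. Along a maximizing sequence they are consequently bounded away from zero. Let $(x,y)$ be the limit of a convergent maximizing sequence. Then $z(y)\in\La_+$ and $h(z(y))>0$, so $z(y)\in\La_{++}$. By the upper semicontinuity of the $g_a$, the pair $(x,y)$ lies in $\Omega$ and maximizes $\calF$.

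Fix this pair and write $z=z(y)$. Let $F$ be the face of $\Pi$ which contains $x$ in its relative interior, and let
$$L=\{a\in E':\ x_a+\psi(x_a)\Phi_a(z)<\lceil x_a\rceil\}.$$
Suppose that $L$ is empty, and take any vertex $\xi$ of $F$. A coordinate that vanishes at $x$ vanishes on $F$, so $\xi_a\le\lceil x_a\rceil<y_a$ for $a\in E'$. Hence
$$e+\sum_{a\in E'}(y_a^0-\xi_a)v_a\ge z\ge0,$$
which is \eqref{goal}. It remains to derive a contradiction from the assumption $L\ne\emptyset$.

{\em Step 2: the admissible directions.} Write $\psi_a=\psi(x_a)$ and $\psi_a'=\psi'(x_a)$, and evaluate $\Phi_a$ and its derivatives at $z$ unless another point is indicated. For $a\in L$ we have $0<x_a<1$ and $\psi_a\Phi_a<1$. Thus $\Phi_a<1/c$ by \eqref{psi}, and
\begin{equation}\label{small}
|1+\psi_a'\Phi_a|\le2,\qquad\psi_a\Phi_a^2\le1/c,\qquad a\in L.
\end{equation}

Let $T\subset\bR^L$ be the coordinate projection of the linear space parallel to $F$. That space is spanned by the edge directions of $F$, so $T$ has a basis of vectors with at most $s$ non-zero entries each. No coordinate $a\in L$ is constant on $F$, because $0<x_a<1$ and the vertices of $F$ are integral. The supports of the basis vectors therefore cover $L$, and
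\begin{equation}\label{dim}
\dim T\ge|L|/s .
\end{equation}

Given $(\tau,\eta)\in T\times\bR^L$, put $w=\sum_{a\in L}\eta_av_a$. For small real $\la$, move $x$ along a line in $F$ so that $x_a$ becomes $x_a+\la\tau_a$ for $a\in L$. Replace $y_a$ by $y_a+\la\eta_a$ for $a\in L$, and keep the other $y_a$ fixed. Then $z$ becomes $z-\la w$, and none of the numbers $\lceil x_a\rceil$ changes. For $a\in E'\setminus L$ we had $f_a=\lceil x_a\rceil$, so $g_a$ does not fall below its value at $\la=0$. For $a\in L$ the new value of $g_a$ is
$$g_a(\la)=y_a+\la\eta_a-x_a-\la\tau_a-\psi(x_a+\la\tau_a)\,\Phi_a(z-\la w).$$
Hence the new pair lies in $\Omega$, and the smooth function
$$G(\la)=\log h(z-\la w)+\sum_{a\in L}\log g_a(\la)$$
has a local maximum at $\la=0$.

{\em Step 3: the first variation.} Put $\rho_a=1/g_a(0)>0$ and
$$U=\Phi_0+\sum_{a\in L}\rho_a\psi_a\Phi_a ,$$
where $\Phi_0=-\log h$. Here $U$ is a function on $\La_{++}$, and the coefficients $\rho_a\psi_a$ are constants. Taking $\tau=0$ and letting $\eta$ be the $a$-th coordinate vector $\mathbf 1_a$, we get from $G'(0)=0$ that
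\begin{equation}\label{first}
\rho_a=-D_{v_a}U(z),\qquad a\in L.
\end{equation}
Consider the following two quadratic forms on $\bR^L$:
$$N(\eta)=\sum_{a\in L}\rho_a\Phi_a\eta_a^2,\qquad Q(\eta)=D_w^2U(z).$$
The form $N$ is positive definite. By \eqref{convex}, $Q$ is positive semidefinite, and in fact
\begin{equation}\label{J}
J(\eta):=\sum_{a\in L}\rho_a\psi_a\frac{(D_w\Phi_a)^2}{\Phi_a}\le\frac12Q(\eta).
\end{equation}
Apply \eqref{shift} in the direction $v_a$ to each term of $U$. Together with \eqref{first} and $\|v_a\|_{\infty,z}\le\Phi_a$ this gives
$$Q(\mathbf 1_a)\le2p\,\|v_a\|_{\infty,z}\,\rho_a\le2p\,N(\mathbf 1_a).$$
The vectors $\mathbf 1_a$ are orthogonal for the Euclidean structure $N$. So the trace of $Q$ with respect to $N$ satisfies
\begin{equation}\label{trace}
\tr_NQ\le2p\,|L| .
\end{equation}

{\em Step 4: the second variation.} We now use $\eta$ to cancel the first-order drift. Let $W$ be the space of pairs $(\tau,\eta)\in T\times\bR^L$ with $g_a'(0)=0$ for all $a\in L$, that is,
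\begin{equation}\label{W}
\eta_a=(1+\psi_a'\Phi_a)\tau_a-\psi_aD_w\Phi_a,\qquad a\in L.
\end{equation}
These are $|L|$ homogeneous linear equations, so $\dim W\ge|L|/s$ by \eqref{dim}. For $(\tau,\eta)\in W$ we have
$$0\ge G''(0)=2cN(\tau)+2\sum_{a\in L}\rho_a\psi_a'\tau_aD_w\Phi_a-Q(\eta).$$
Since $(\psi_a')^2\le c\psi_a$, the inequality between the arithmetic and geometric means yields
$$2|\psi_a'\tau_aD_w\Phi_a|\le\frac c2\Phi_a\tau_a^2+2\psi_a\frac{(D_w\Phi_a)^2}{\Phi_a}.$$
Thus $\frac32cN(\tau)\le Q(\eta)+2J(\eta)$, and \eqref{J} gives
\begin{equation}\label{tau}
N(\tau)\le\frac{4}{3c}\,Q(\eta).
\end{equation}
In particular $\eta=0$ forces $\tau=0$. The vectors $\eta$ which occur in $W$ therefore form a subspace $W'\subset\bR^L$ of dimension at least $|L|/s$.

By \eqref{W} and \eqref{small}, $\eta_a^2\le5\big(\tau_a^2+\psi_a^2(D_w\Phi_a)^2\big)$. Multiply by $\rho_a\Phi_a$, sum over $L$, and use \eqref{small}, \eqref{J} and \eqref{tau}. For $\eta\in W'$ the result is
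$$N(\eta)\le5\Big(N(\tau)+\frac{J(\eta)}c\Big)\le\frac{55}{6c}\,Q(\eta).$$
As $Q$ is positive semidefinite and $c=19sp$, we conclude that
$$\tr_NQ\ge\frac{6c}{55}\dim W'\ge\frac{114}{55}\,p\,|L|>2p\,|L| .$$
This contradicts \eqref{trace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polytope}]
Let $\delta>0$. The form $h(u)h(u')$ on $\bR^n\times\bR^n$ is hyperbolic with respect to $(\delta e,\delta e)$, with closed cone $\La_+\times\La_+$. The image of $\Pi$ under $x\mapsto(x_a,1-x_a)_{a\in E}$ is a polytope of type $2s$. Attach the vector $(v_a,0)$ to the coordinate $x_a$ and the vector $(0,v_a)$ to the coordinate $1-x_a$. With respect to $(\delta e,\delta e)$ both have $p$-norm $\|v_a\|_p/\delta$. Proposition \ref{onesided} provides a vertex $\xi$ of $\Pi$ such that, for both signs,
$$\pm\sum_{a\in E}(\xi_a-x_a)v_a\le\delta e+\frac{50sp}{\delta}\,V,\qquad V=\sum_{a:\,0<x_a<1}\|v_a\|_p\,v_a .$$
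If $\|V\|>0$, choose $\delta=\sqrt{50sp\|V\|}$. Otherwise let $\delta\to0$ and use that $\Pi$ has finitely many vertices.
\end{proof}

To pass to Theorem \ref{matroid} we need a standard property of base polytopes. It follows from Edmonds' description \cite{E} of $\Pi(M)$ in terms of the rank function $\rk$ of $M$:
$$\Pi(M)=\Big\{x\in\bR^E:\ \sum_{a\in E}x_a=\rk E,\ \ \sum_{a\in S}x_a\le\rk S\text{ for all }S\subset E\Big\}.$$

\begin{lemma}\label{box}
Let $q\ge1$ be an integer and let $b\in\bZ^E$. If the polytope $(q\Pi(M)-b)\cap[0,1]^E$ is not empty, then it is of type $2$.
\end{lemma}

\begin{proof}
Let $u$ lie in the relative interior of a face. The family of sets $S$ with $\sum_{a\in S}(u_a+b_a)=q\rk S$ contains $E$, and by submodularity it is closed under intersections. Its indicator vectors therefore span the same space as the indicator vectors of the blocks of the partition of $E$ which the family generates. By inclusion and exclusion, the latter vectors are integer combinations of the former.

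The affine hull of the face is thus obtained by prescribing an integer sum on each block and setting some coordinates equal to $0$ or $1$. If the face is a vertex, then each block has at most one further coordinate, so the vertex is integral. If the face is an edge, then one block has two further coordinates and every other block has at most one. Only two coordinates vary along such an edge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matroid}]
Write $X(x)=\sum_ax_av_a$. Convex combinations of the vertices with dyadic coefficients are dense in $\Pi(M)$, and $M$ has finitely many bases. By continuity we may assume that $2^Kx\in\bZ^E$ for some $K\ge0$. Starting from $x^{(K)}=x$, we construct points $x^{(k)}\in\Pi(M)\cap2^{-k}\bZ^E$ for $k=K-1,\dots,0$.

Suppose that $x^{(k)}$ is given, with $k\ge1$. Put $q=2^{k-1}$, $b=\lfloor qx^{(k)}\rfloor$ and $u=qx^{(k)}-b$. If $0<u_a<1$, then $x_a^{(k)}\ge2^{-k}$. Hence
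$$p\sum_{a:\,0<u_a<1}\|v_a\|_p\,v_a\le2^k\kappa\,X(x^{(k)}).$$
Apply Theorem \ref{polytope} with $s=2$ to the point $u$ of the polytope in Lemma \ref{box}. If $\xi$ is the resulting vertex, then $x^{(k-1)}=(b+\xi)/q$ lies in $\Pi(M)\cap2^{-(k-1)}\bZ^E$, and
$$\Delta_k:=\|X(x^{(k-1)})-X(x^{(k)})\|\le2\beta_k\|X(x^{(k)})\|^{1/2},\qquad\beta_k=20\cdot2^{-k/2}\sqrt\kappa .$$

Let $\mu_k=\mu+\sum_{j=k+1}^K\Delta_j$. Then $\|X(x^{(k)})\|\le\mu_k$, and so
$$\mu_{k-1}\le\mu_k+2\beta_k\sqrt{\mu_k}\le(\sqrt{\mu_k}+\beta_k)^2 .$$
Since $\sum_{k\ge1}\beta_k=20(1+\sqrt2)\sqrt\kappa\le50\sqrt\kappa$, we get $\mu_0\le(\sqrt\mu+50\sqrt\kappa)^2$. The integral point $x^{(0)}$ of $\Pi(M)$ is the indicator vector of a basis, and $\|X(x^{(0)})-X(x)\|\le\mu_0-\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thin}]
For (1), let $x$ be the average of the indicator vectors of $k$ disjoint bases. For (2), use the form $h(u_1)\cdots h(u_k)$ and the partition matroid on $E\times\{1,\dots,k\}$ whose bases are the graphs of the maps $E\to\{1,\dots,k\}$. Attach to $(a,i)$ the vector which is $v_a$ in the $i$-th slot and $0$ elsewhere, and let all coordinates of $x$ equal $1/k$. In both cases $\mu\le1/k$, and Theorem \ref{matroid} applies.
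\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Clearly $\calD(\eps,r)\le1$. Apply Theorem \ref{polytope} to the centre of the cube, with $p$ and $\kappa$ as in Remark \ref{choice}, and put $\sigma_a=2\xi_a-1$. This gives
$$\Big\|\sum_a\sigma_av_a\Big\|\le20\sqrt{2\kappa}\le50\sqrt{\eps(1+\log r)},$$
which proves the upper bound.

For the lower bound we use a form of the kind that defines multifocal ellipses (cf.~\cite{NPS}). Let $m,k\ge1$. For $t\in\bR$ and $u_1,\dots,u_m\in\bR^k$ put
$$h(t,u_1,\dots,u_m)=\prod_{\theta\in\{\pm1\}^m}\big(t+\theta_1|u_1|+\dots+\theta_m|u_m|\big),$$
where $|\cdot|$ is the Euclidean norm. The product is even in each $|u_i|$, so $h$ is a form of degree $2^m$. It is hyperbolic with respect to $e=(1,0,\dots,0)$, and the entries of $Z(t,u_1,\dots,u_m)$ are the factors of the product. In particular
$$\|(t,u_1,\dots,u_m)\|=|t|+|u_1|+\dots+|u_m| .$$
Let $w_a$ run through the $mk$ coordinate vectors other than $e$, and set $v_a=(e+w_a)/(2mk)$. Then $v_a\in\La_+$ has norm $1/(mk)$ and rank $2^{m-1}$, and $\sum_av_a\le e$. For every choice of signs,
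$$\Big\|\sum_a\sigma_av_a\Big\|\ge\frac{m\sqrt k}{2mk}=\frac1{2\sqrt k}.$$

Now take $m=\lfloor\min\{1+\log_2r,\ 1/\eps\}\rfloor$ and $k=\lceil1/(m\eps)\rceil$. The ranks are then at most $r$ and the norms at most $\eps$. Moreover $k\le2/(m\eps)$ and $2m\ge\min\{1+\log r,\ 1/\eps\}$. Hence
$$\calD(\eps,r)\ge\sqrt{m\eps/8}\ge\tfrac14\min\big\{1,\sqrt{\eps(1+\log r)}\big\}.$$
\end{proof}

\section{Remarks and open questions}

The factor $\sqrt s$ in Theorem \ref{polytope} has the right order. To see this, take $h(t)=t$, $e=1$ and $p=1$, let $\Pi$ be the main diagonal of $[0,1]^s$ with midpoint $x$, and let all $v_a$ equal $1$. The error is $s/2$ at both vertices, while the bound is $10\sqrt2\,s$. A similar example shows that Theorem \ref{matroid} does not extend to common bases of two matroids.

\begin{proposition}
For every $k\ge2$ there are two partition matroids on one ground set, a convex combination $x$ of their common bases, and numbers $v_a\in[0,1/k]$ with $\sum_av_a=1$, such that $|\sum_{a\in B}v_a-\sum_ax_av_a|=1/2$ for every common basis $B$.
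\end{proposition}

\begin{proof}
The two perfect matchings of a cycle of length $2k$ are the common bases of two partition matroids. Let $x$ be their average, and let $v_a$ equal $1/k$ on one matching and $0$ on the other.
\end{proof}

For matrices, positivity can be dropped from Theorem \ref{polytope}. Write a Hermitian matrix as $A_a=A_a^+-A_a^-$, with $|A_a|=A_a^++A_a^-$. Attach $A_a^+$ to the coordinate $x_a$ and $A_a^-$ to the coordinate $1-x_a$. This doubles the type, and we obtain a vertex $\xi$ with
$$\Big\|\sum_a(\xi_a-x_a)A_a\Big\|\le20\sqrt{sp}\;\Big\|\sum_a\|A_a\|_p\,|A_a|\Big\|^{1/2}.$$
If all $A_a$ have rank at most $r$, can the right-hand side be replaced by a constant multiple of $\sqrt{s(1+\log r)}\,\|\sum_aA_a^2\|^{1/2}$? Our argument gives this when the non-zero singular values of each $A_a$ are within a bounded factor of one another.

The example in the proof of Theorem \ref{rank} shows that the term of order $\sqrt{\kappa\mu}$ in Theorem \ref{matroid} cannot be improved. We do not claim the same for the term of order $\kappa$. When $\mu$ is comparable to the norms $\|v_a\|$, we lose a factor of order $\log r$, whereas \cite{HO} loses $\log d/\log\log d$. This suggests a common refinement.

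\begin{conjecture}
There is an absolute constant $C$ with the following property. If $r\ge3$, the vectors $v_a\in\La_+$ have norm at most $1$ and rank at most $r$, and $x\in\Pi(M)$ satisfies $\sum_ax_av_a\le e$, then $M$ has a basis $B$ with $\|\sum_{a\in B}v_a\|\le C\log r/\log\log r$.
\end{conjecture}

Finally, our theorems are existence statements, but Steps 2--4 in the proof of Proposition \ref{onesided} use only local optimality. We do not know whether they can be turned into an algorithm which finds the basis of Theorem \ref{matroid} in polynomial time, given oracles for $M$ and $h$.

\end{document}
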